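\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{definition}[equation]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[A Wegner estimate at all energies]{A Wegner estimate at all energies for the Anderson--Bernoulli model on the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model on $\Z^d$, $d \geq 2$, with an arbitrary bounded and non-constant i.i.d.\ potential, such as a Bernoulli potential. We prove that the spectrum in a cube of side $L$ stays at distance $e^{-L^\beta}$ from any given energy, outside an event of stretched exponentially small probability. There is no assumption on the energy or the strength of the disorder, and localization is not used. It follows that the integrated density of states is weakly H\"older continuous on the whole line. The proof combines a unique continuation theorem that exploits the symmetry of the operator with an inverse Littlewood--Offord argument for eigenfunctions.
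\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Wegner estimate}

Let
\begin{equation*}
H = -\Delta + V
\end{equation*}
act on $\ell^2(\Z^d)$, where $\Delta$ is the nearest neighbor Laplacian and the values $V_x$ of the potential are independent, identically distributed, bounded, and not almost surely constant. The main example is the Anderson--Bernoulli model, in which $V_x$ takes two values. Write $H_\Lambda$ for the restriction of $H$ to a finite set $\Lambda$ with zero boundary conditions.

A Wegner estimate says that $H_\Lambda$ is unlikely to have an eigenvalue very close to a given energy. When $V_x$ has a bounded density, it follows by averaging over the potential. When $V_x$ has atoms, this averaging is not available. We prove an estimate that needs no regularity.

\begin{theorem}
\label{t.wegner}
Let $d \geq 2$ and $\kappa = 1/(500d)$. There is a $t_0$, depending only on $d$ and the law of $V_0$, such that, for every energy $E \in \R$, every cube $\Lambda \subseteq \Z^d$ of side length $L$, and every $t_0 \leq t \leq L$,
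\begin{equation*}
\P[\dist(E, \sigma(H_\Lambda)) \leq e^{-t}] \leq L^d e^{-t^\kappa}.
\end{equation*}
\end{theorem}

\begin{corollary}
\label{c.ids}
The density of states measure $\mathcal N$ of $H$ satisfies
\begin{equation*}
\mathcal N((E - \ep, E + \ep)) \leq C \exp(- c (\log \ep^{-1})^\kappa) \quad \mbox{for all } E \in \R \mbox{ and } 0 < \ep < 1,
\end{equation*}
where $C, c > 0$ depend only on $d$ and the law of $V_0$.
\end{corollary}

With $t = L^\beta$, Theorem \ref{t.wegner} gives $\P[\dist(E,\sigma(H_\Lambda)) \leq e^{-L^\beta}] \leq L^{-q}$ for every $\beta \in (0,1)$, every $q$, and all large $L$. This is hypothesis (P2) in the multiscale analysis of von Dreifus--Klein \cite{vDK}. That classical argument, which derives localization from a resolvent estimate at one scale, therefore applies to every bounded non-constant law.

\subsection{Background}

The following results describe what was known.

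\begin{itemize}
\item For laws with a bounded density, the estimate is due to Wegner \cite{Wegner}. Carmona--Klein--Martinelli \cite{CKM} treated H\"older continuous laws.
\item For arbitrary laws, an estimate at all energies was proved on $\Z$ in \cite{CKM} and on strips by Klein--Lacroix--Speis \cite{KLS}. Both proofs use products of random matrices.
\item For Bernoulli laws in dimensions $d \geq 2$, Wegner estimates have been obtained inside a multiscale induction, where the eigenfunctions are already known to be localized at the previous scale. This method is due to Bourgain--Kenig \cite{BK} in the continuum; see also Germinet--Klein \cite{GK}. Near the spectral edge it was carried out on $\Z^2$ by Ding--Smart \cite{DS}, on $\Z^3$ by Li--Zhang \cite{LZ}, and on every $\Z^d$ by Li--Liu--Zhang \cite{LLZ}. Li \cite{Li} treated large disorder on $\Z^2$ away from finitely many energies. These arguments rest on Sperner's theorem and give polynomially small probabilities.
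\item At a general energy, Craig--Simon \cite{CS} proved $\mathcal N((E-\ep,E+\ep)) \leq C / \log \ep^{-1}$. Their bound holds for all bounded ergodic potentials and does not use the randomness.
\end{itemize}

Ding and Smart \cite[Section 1.4]{DS} state the expectation that the Bernoulli model has no eigenvalue within $e^{-L^{1-\ep}}$ of a given energy, except with probability $e^{-L^{1-\ep}}$, and they note that no estimate of this kind was available. To our knowledge, at a general energy it was not known that this probability tends to zero. Theorem \ref{t.wegner} proves the expected statement in every dimension $d \geq 2$, but with a smaller exponent in the probability. We have not optimized $\kappa$, and our method does not bring it close to $1$. In particular, we do not prove H\"older continuity of the integrated density of states.

We also do not address localization on the whole spectrum in two dimensions. A recent preprint \cite{OAI} announces pure point spectrum there for the uniform law, and the Bernoulli case remains open.

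\subsection{Local estimate}

We deduce Theorem \ref{t.wegner} from an estimate for approximate eigenfunctions that are visible at a given site. Let $Q_b = [-b,b]^d \cap \Z^d$, and let $\| \cdot \|$ be the $\ell^2$ norm.

\begin{theorem}
\label{t.main}
If $d \geq 2$, $n$ is a sufficiently large integer, $b = n^{400d}$, $\Lambda \supseteq Q_{3b}$ is finite, and $E \in \R$, then the probability that there is a $\psi : \Lambda \to \R$ with
\begin{equation*}
\| \psi \| = 1, \quad |\psi(0)| \geq e^{-nb}, \quad \mbox{and} \quad \| (H_\Lambda - E) \psi \| \leq \exp(-n^{410d})
\end{equation*}
is at most $e^{-n}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t.wegner}]
Let $n = \lceil t^\kappa \rceil$, so that $n^{410d} \leq t \leq L$. We may assume $L^d \leq e^n$. A normalized eigenfunction $\psi$ has a site where $|\psi| \geq e^{-n}$. We move this site away from the boundary. If $e = \pm e_i$ and $x, x + e \in \Lambda$, then the equation at $x+e$ gives $|\psi(x')| \geq c |\psi(x)|$ for one of the sites $x' = x + e$, $x + 2e$, or $x + e \pm e_l$ with $l \neq i$. For $i = 1, \dots, d$ in turn, we take such steps until the distance to the two faces orthogonal to $e_i$ is at least $6 \cdot 4^{d-i} b$. The later steps reduce this distance by at most one third. We end at a site $x$ with $x + Q_{3b} \subseteq \Lambda$ and $|\psi(x)| \geq e^{-n - Cb} \geq e^{-nb}$. Now apply Theorem \ref{t.main} and a union bound over $x$.
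\end{proof}

\begin{proof}[Proof of Corollary \ref{c.ids}]
Let $\ep = e^{-t}$ with $t$ large. Cutting $\Z^d$ into cubes of side $L$ changes $H$ by an operator of rank at most $C/L$ per site. Hence $\mathcal N((E-\ep,E+\ep)) \leq C/L + L^d e^{-t^\kappa}$ for $L \geq t$. Take $L = \lceil \exp(t^\kappa/(2d)) \rceil$.
\end{proof}

\subsection{Outline}

Suppose that the event in Theorem \ref{t.main}, which we call a resonance, has probability larger than $e^{-n}$. Conditioning on it costs little entropy. So, if we change the potential at a typical site $y$, the resonance can be restored by changing the potential on a fixed set $\Gamma$ of about $n^2$ sites, and this can be done in many ways. Each way imposes an algebraic equation on the Green's function between $y$ and $\Gamma$. In Sections \ref{s.rigid} and \ref{s.proof} we show that these equations force the ratio of two resonant eigenfunctions at $y$ to lie very close to a short list of numbers. The list is the same for all $y$ and is described by few bits.

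A linear combination of three such eigenfunctions, with coefficients from a short list, then nearly vanishes at a prescribed pair of sites. In Section \ref{s.zeros} we show that this is unlikely at many pairs, unless the combination is small throughout the neighborhood of the pair. The unique continuation theorem of Section \ref{s.uc} excludes the last possibility. It bounds the solution from below on every small cube. Such a bound fails for general local solutions on the lattice, which can vanish on a half space, and our proof uses the symmetry of $H_\Lambda$.

Several ideas are borrowed. The plan of showing that a likely singularity has a short description comes from the theory of Bernoulli matrices, starting with Kahn--Koml\'os--Szemer\'edi \cite{KKS}, and Lemma \ref{l.odlyzko} is a variant of a lemma of Odlyzko \cite{Odlyzko}. The propagation of largeness along diagonals by fresh randomness is from Ding--Smart \cite{DS}. The choice of a boundary with sparse Cauchy data in Lemma \ref{l.key}, and the volume argument in Section \ref{s.volume}, are adapted from Li--Liu--Zhang \cite{LLZ}. Lemma \ref{l.sard} is a form of Yomdin's quantitative Sard theorem \cite{Yomdin}.

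\section{Preliminaries}

\subsection{Two-valued potentials}

By Aizenman--Germinet--Klein--Warzel \cite[Theorem 2.1]{AGKW}, the variable $V_0$ has the law of $a(U) + a'(U) \xi$, where $U$ is uniform on $(0,1)$, $\xi$ is an independent non-constant Bernoulli variable, and $\inf a' > 0$. We use this decomposition at every site and condition on the uniform variables. We may assume that $E$ is within distance $1$ of the possible spectrum.

Thus the variables $W_x = 2d + V_x - E$ are independent and uniformly bounded. Each takes two values, at least $\delta$ apart, and each value has probability at least $p$. Here $\delta, p > 0$ depend only on the original law. From now on a \emph{potential} is one of the $2^{|\Lambda|}$ possible values of $W$. We write $M = M_W = H_\Lambda - E$, so that
\begin{equation*}
(M u)(x) = W_x u(x) - \sum_{x' \in \Lambda,\ |x' - x| = 1} u(x').
\end{equation*}
Since $M$ is symmetric, we have Green's identity
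\begin{equation}
\label{e.green}
\sum_{x \in \Lambda} (W_x - W'_x) u(x) u'(x) = \langle M_W u, u' \rangle - \langle u, M_{W'} u' \rangle.
\end{equation}

\subsection{The Cauchy problem}
\label{s.cauchy}

We call $x_1$ the \emph{time} of the site $x$. The equation $(Mu)(x - e_1) = 0$ reads
\begin{equation}
\label{e.rec}
u(x) = W_{x-e_1} u(x - e_1) - u(x - 2 e_1) - \sum_{l \geq 2} \sum_\pm u(x - e_1 \pm e_l).
\end{equation}
In particular, if $|u(x)| \geq 2 |(Mu)(x-e_1)|$, then $|u| \geq c |u(x)|$ at one of the sites on the right side. The same holds with any $\pm e_i$ in place of $e_1$. This is the \emph{cone property} of \cite{LZ}.

Suppose that $F \subseteq \Omega \subseteq Q_b$, and that all sites in \eqref{e.rec} belong to $\Omega$ whenever $x \in \Omega \setminus F$. For $\theta \in \R^F$, let $u^\theta : \Omega \to \R$ be equal to $\theta$ on $F$ and satisfy \eqref{e.rec} on $\Omega \setminus F$. We also allow vector valued $\theta$. Induction on time gives the following three facts.

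\emph{Stability.} We have $|u^\theta| \leq e^{Cb} \max |\theta|$. If $|u - \theta| \leq \ep$ on $F$ and $|(Mu)(x-e_1)| \leq \ep$ for $x \in \Omega \setminus F$, then $|u - u^\theta| \leq e^{Cb} \ep$ on $\Omega$.

\emph{Causality.} Let $\nu \in \R^d$ satisfy $\nu_1 = |\nu|_\infty = 1$, and call $x \cdot \nu$ the \emph{height} of $x$. No site in \eqref{e.rec} is higher than $x$. Consequently $u^\theta(z)$ depends on $W_x$ only if $z \cdot \nu \geq x \cdot \nu + 1$.

\emph{Variation.} Let $K(z,x)$ be the total weight of the paths in $\Omega \setminus F$ from $x + e_1$ to $z$, where a step from $x'$ to $x' + e_1$ has weight $W_{x'}$, the steps $2e_1$ and $e_1 \pm e_l$ with $l \geq 2$ have weight $-1$, and weights multiply along a path. If the heights of the sites of $X \subseteq \Omega$ differ by less than $1$, then
\begin{equation}
\label{e.var}
u^\theta(z) = u^\theta_0(z) + \sum_{x \in X} K(z,x) W_x u^\theta(x),
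\end{equation}
where $u_0^\theta$ is the solution with $W$ replaced by $0$ on $X$. None of $u_0^\theta$, $K(\cdot,x)$, and $u^\theta(x)$, for $x \in X$, depends on $W|_X$.

If $z = x + (j+1) e_1 + \xi$ with $\xi_1 = 0$ and $|\xi|_1 = j$, then only the steps $e_1 \pm e_l$ can occur. When all such paths stay in $\Omega \setminus F$, this gives
\begin{equation}
\label{e.multi}
K(z,x) = (-1)^j \frac{j!}{|\xi_2|! \cdots |\xi_d|!}.
\end{equation}

\subsection{Notation}

The constants $C > 1 > c > 0$ depend only on $d$ and the law of $V_0$, and may change from line to line. The product $\xi \alpha$ of two vectors is taken coordinatewise, and the dot product of complex vectors is bilinear. We use the standard fact that $k$ affine functions on $\R^D$ have at most $(2k+1)^D$ joint sign patterns.

Given finitely many vectors $v_j \in \R^k$ and $s > 0$, their \emph{$s$-span} is the span of the eigenvectors of $\sum_j v_j v_j^T$ with eigenvalue larger than $s^2$. Each $v_j$ is within distance $s$ of the $s$-span. Each $v$ in the $s$-span satisfies $\sum_j (v \cdot v_j)^2 \geq s^2 |v|^2$, and equals $\sum_j c_j v_j$ with coefficients that depend linearly on $v$ and satisfy $\sum_j c_j^2 \leq s^{-2} |v|^2$.

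\section{Unique continuation}
\label{s.uc}

\subsection{Statement}

A \emph{segment} is a possibly empty set of consecutive sites on a line parallel to $e_2$.

\begin{theorem}
\label{t.uc}
There is a constant $C_0$ such that, if
\begin{enumerate}
\item $R \geq C$ and $m = d^2 R^2$
\item $R^3 \leq b \leq e^{\sqrt R}$, $Q_{3b} \subseteq \Lambda$, and $\lambda \geq b R^{d+2}$
\item $\Gamma \subseteq Q_b$ is a segment with $|\Gamma| \leq \sqrt R$,
\end{enumerate}
then, with probability at least $1 - e^{-cR}$, every $u : \Lambda \to \R$ with
\begin{equation*}
\| u \| \leq 1, \quad \| M u \|_{\ell^2(\Lambda \setminus \Gamma)} \leq e^{-C_0 \lambda}, \quad \mbox{and} \quad \max_{Q_{b+1}} |u| \geq e^{-\lambda}
\end{equation*}
satisfies $\max_{y + Q_m} |u| \geq e^{-C_0 \lambda}$ for all $y \in Q_{2b}$ at $\ell^\infty$ distance at least $b/100$ from $\Gamma$.
\end{theorem}

\subsection{Basic lemma}

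Let $\xi \in \R^k$ be the restriction of $W$ to $k$ sites.

\begin{lemma}
\label{l.odlyzko}
If $\mathcal D, Y \subseteq \R^k$ are subspaces, $\dim \mathcal D \leq D$, and $s, i > 0$, then the probability that some $\alpha \in \mathcal D$ satisfies
\begin{equation*}
|\{ x : |\alpha_x| \geq s \}| \geq \dim Y + i \quad \mbox{and} \quad \dist(\xi \alpha, Y) \leq \delta s / (5k)
\end{equation*}
is at most $(7k)^D (1-p)^i$.
\end{lemma}

\begin{proof}
Take a maximal minor of a basis of $Y$. By Cramer's rule, this gives a set $J$ of $\dim Y$ coordinates and numbers $|T_{xx'}| \leq 1$ such that $v_x = \sum_{x' \in J} T_{xx'} v_{x'}$ for all $v \in Y$. Condition on $\xi|_J$, and let $\ell_x(\alpha) = \sum_{x' \in J} T_{xx'} \xi_{x'} \alpha_{x'}$. If $\alpha$ is as in the statement, then $|\xi_x \alpha_x - \ell_x(\alpha)| < \delta s/2$. So, if $|\alpha_x| \geq s$, then $\xi_x$ takes whichever of its two values is nearer to $\ell_x(\alpha)/\alpha_x$.

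Let $\bar \xi_x$ be the midpoint of these two values. The signs of the $3k$ affine functions $\alpha_x \pm s$ and $\ell_x(\alpha) - \bar \xi_x \alpha_x$ on $\mathcal D$ determine a set of at least $i$ coordinates outside $J$, together with the values of $\xi$ on it. Take a union bound over the sign patterns.
\end{proof}

\subsection{Key lemma}

We show that a solution cannot drop steeply across a plane. Near such a drop, the solution is determined by few Cauchy data. Green's identity, applied to pairs of potentials that differ on two adjacent layers, then imposes too many conditions.

\begin{lemma}
\label{l.key}
Let $C_1 = 20^{2d+1}$. If
\begin{enumerate}
\item $R \geq C$, $\sigma \geq R^{d+1}$, $U \geq 1$, and $|\nu|_\infty = 1$
\item $|\Gamma| \leq \sqrt R$ and $z + Q_R \subseteq \Lambda \setminus \Gamma$,
\end{enumerate}
then the probability that there is a $u : \Lambda \to \R$ with
\begin{equation*}
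\begin{cases}
\| u \| \leq U \mbox{ and } \| M u \|_{\ell^2(\Lambda \setminus \Gamma)} \leq U^{-1} e^{-C_1 \sigma} \\
u(z) = 1 \\
|u(x)| \leq e^{\sigma ((x-z) \cdot \nu + 1)} \mbox{ for } x \in z + Q_R
\end{cases}
\end{equation*}
is at most $e^{-cR}$.
\end{lemma}

\begin{proof}
By a symmetry of the lattice, we may assume $z = 0$ and $\nu_1 = 1$.

{\bf Step 1.} We find a slab with few Cauchy data. Suppose that $u$ exists. For $0 \leq i \leq 2d$, let $\rho_i = \lfloor (i+1) R/(2d+2) \rfloor$ and $t_i = 20^{i+1}$, and let $N_i$ be the size of
\begin{equation*}
S_i = \{ x \in Q_{\rho_i} : x \cdot \nu < t_i \mbox{ and } |u(x)| \geq e^{-t_i \sigma} \}.
\end{equation*}
Following the cone property backwards in time from $0$ gives $cR$ sites of $Q_{\rho_0}$, of height at most $0$, where $|u| \geq e^{-CR}$. So $N_0 \geq cR$. Since $N_{2d} \leq (2R+1)^d$, there is an $i < 2d$ with $N_{i+1} \leq \sqrt R N_i$. Write $t = t_i$ and $N = N_i \geq cR$.

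Choose $\rho \in [\rho_i + 3, \rho_{i+1}]$ such that $P = S_{i+1} \cap (Q_\rho \setminus Q_{\rho-2})$ has size $D \leq CN/\sqrt R$. Let $\Omega = \{ x \in Q_\rho : x \cdot \nu < 20t \}$ and $F = \Omega \setminus Q_{\rho - 2}$. Let $\theta$ equal $u$ on $P$ and $0$ on $F \setminus P$. By stability,
\begin{equation}
\label{e.close}
|u - u^\theta| \leq e^{-19 t \sigma} \quad \mbox{on } \Omega.
\end{equation}
The sites of $S_i$ have heights in $[-t-1,t)$. So, for some integer $j \in [-t-1,t)$, the layer $\Pi = \{ x \in Q_{\rho_i} : j \leq x \cdot \nu < j+1 \}$ contains $cN$ of them. Thus
\begin{equation*}
X = \{ x \in \Pi : |u^\theta(x)| \geq e^{-2t\sigma} \}
\end{equation*}
has size $k \geq cN$.

Given $N$, there are at most $R^{CN/\sqrt R}$ choices of $(i,\rho,P,j)$. Fix one, and condition on $W$ outside $\Pi \cup (\Pi + e_1)$. By causality, $u^\theta|_\Pi$ is now a fixed linear function of $\theta \in \R^P$. Counting sign patterns, there are at most $R^{CN/\sqrt R}$ choices of $X$. Fix one, and condition on $W$ outside $X \cup (X + e_1)$. It suffices to show that the conditional probability that a $u$ with these data exists is at most $e^{-ck}$, since we can then sum over the choices and over $N \geq cR$. Note that $D + |\Gamma| \leq Ck/\sqrt R$ and $4^k \leq e^\sigma$.

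{\bf Step 2.} We write down Green's identity. Let $\xi, \eta \in \R^X$ be the values of $W$ on $X$ and $X + e_1$. Let $\mathcal F$ be the set of $(\xi,\eta)$ for which a $u$ with the fixed data exists, and choose one such $u$ for each member of $\mathcal F$. Let $\alpha, \beta \in \R^X$ be the values of $u^\theta$ on $X$ and $X + e_1$. By causality and \eqref{e.var},
\begin{equation*}
\alpha = A \theta \quad \mbox{and} \quad \beta = B \theta + T(\xi \alpha),
\end{equation*}
where the matrices $A$, $B$, and $T_{xx'} = K(x+e_1,x')$ do not depend on $(\xi,\eta)$. The entries of $T - I$ vanish unless $x_1 > x_1'$. Thus $(T - I)^{2R+1} = 0$ and $\| T^{-1} \| \leq e^{CR^2} \leq e^\sigma$.

The entries of $\alpha$ and $\beta$ are at most $e^{2t\sigma}$ in size. By \eqref{e.green} and \eqref{e.close}, any two members of $\mathcal F$ satisfy
\begin{equation}
\label{e.green2}
((\xi - \xi') \alpha) \cdot \alpha' + ((\eta - \eta') \beta) \cdot \beta' = \sum_{\Gamma} \left( (Mu) u' - u (M'u') \right) + O(e^{-16t\sigma}).
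\end{equation}

Let $h = \lfloor c_1 k \rfloor$ for a small constant $c_1 > 0$. Let $Y$ be the $e^{-3t\sigma}$-span of the vectors $\xi \alpha$ over all members of $\mathcal F$. If $\dim Y \leq k - h$, then Lemma \ref{l.odlyzko} with $s = e^{-2t\sigma}$ gives $\P[\mathcal F] \leq e^{-ck}$. So we assume $\dim Y > k - h$. For each $\xi$, let $Y_\xi$ be the $e^{-5t\sigma}$-span of the vectors $\eta \beta$ over the $\eta$ with $(\xi,\eta) \in \mathcal F$.

\begin{claim}
$\dim Y_\xi \leq 2h$.
\end{claim}

Write $\gamma \in Y_\xi$ as $\sum_\eta c_\eta \, \eta \beta$, with coefficients linear in $\gamma$ and at most $e^{5t\sigma} |\gamma|$ in size. Consider the conditions
\begin{equation*}
\sum_\eta c_\eta \theta = 0, \quad \sum_\eta c_\eta (u, Mu)|_\Gamma = 0, \quad B^T \gamma = 0, \quad T^T \gamma \in Y.
\end{equation*}
These are at most $2D + 2|\Gamma| + h \leq 2h$ linear conditions. If the claim fails, then some unit vector $\gamma$ satisfies them. For fixed $\xi$, both $\alpha$ and $\beta$ are linear in $\theta$. So summing \eqref{e.green2} against $c_\eta$ leaves
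\begin{equation*}
|(T^T \gamma) \cdot (\xi' \alpha')| = |\gamma \cdot \beta'| \leq e^{-10t\sigma} \quad \mbox{for all } (\xi',\eta') \in \mathcal F.
\end{equation*}
On the other hand, since $T^T \gamma \in Y$, the sum over $\mathcal F$ of the squares of the left side is at least $e^{-6t\sigma - 2\sigma}$. This contradicts $|\mathcal F| \leq e^\sigma$ and proves the claim.

{\bf Step 3.} We bound $\P[\mathcal F]$. First consider the members for which at least $3h$ entries of $\beta$ have size at least $e^{-4t\sigma}$. Given $\xi$, the vector $\beta$ lies in a fixed space of dimension at most $D$, and $\dist(\eta \beta, Y_\xi) \leq e^{-5t\sigma}$. By Lemma \ref{l.odlyzko} for $\eta$, these members have probability at most $(7k)^D (1-p)^h$.

For the other members, $\xi \alpha = T^{-1}(\beta - B\theta)$ is within $e^{-3t\sigma}$ of one of $\binom{k}{3h}$ fixed subspaces of dimension at most $3h + D \leq k/2$. By Lemma \ref{l.odlyzko} for $\xi$, they have probability at most $\binom{k}{3h} (7k)^D (1-p)^{k/2}$. If $c_1$ is small and $R$ is large, both bounds are at most $e^{-ck}$.
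\end{proof}

\subsection{Touching argument}

\begin{proof}[Proof of Theorem \ref{t.uc}]
Let $\mathcal Y$ be the set of sites $y$ in the statement, and let $\ell = \lfloor b/(1000d) \rfloor$. Any two sites of $\mathcal Y$ are joined by a chain in $\mathcal Y$ of at most $C_2 = C_2(d)$ steps of $\ell^\infty$ length at most $\ell/2$.

Start from a site of $Q_{b+1}$ where $|u| \geq e^{-\lambda}$. Apply the cone property $\lceil b/100 \rceil$ times, in a direction $\pm e_1$ that leads away from the time of $\Gamma$. This uses no equation on $\Gamma$, and gives a site of $\mathcal Y$ where $|u| \geq e^{-2\lambda}$. Since $m \leq \ell/2$, it now suffices to prove that, with the stated probability,
\begin{equation*}
\max_{y + Q_\ell} |u| \geq e^{-\lambda'} \quad \mbox{implies} \quad \max_{y + Q_m} |u| \geq e^{-2d\lambda'}
\end{equation*}
for all $u$ as in the statement, all $y \in \mathcal Y$, and all $\lambda' = 2 (2d)^j \lambda$ with $0 \leq j \leq C_2$.

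Assume the first inequality, and let $z$ maximize $|u(x)| e^{-\lambda' |x-y|/\ell}$ over $\Lambda$. The maximum is at least $e^{-2d\lambda'}$. Hence $|u(z)| \geq e^{-2d\lambda'}$ and $|z - y| \leq 2d\ell$, and in particular $z + Q_R \subseteq \Lambda \setminus \Gamma$. If $|z-y| \leq m$, we are done. Otherwise, let $v = (z-y)/|z-y|$. For $x \in z + Q_R$,
\begin{equation*}
|x - y| \leq |z - y| + (x-z) \cdot v + \tfrac{1}{2d}.
\end{equation*}
Thus, if $C_0$ is large, $u/u(z)$ is as in Lemma \ref{l.key} with $\nu = v/|v|_\infty$, $\sigma = |v|_\infty \lambda'/\ell$, and $U = e^{2d\lambda'}$. These parameters are determined by $(y,z,j)$, for which there are at most $e^{C \sqrt R}$ choices. A union bound finishes the proof.
\end{proof}

\section{Prescribed zeros}
\label{s.zeros}

\subsection{Statement}

In this section $n$ is large, $b = n^{400d}$, $m = d^2 n^8$, and $Q_{3b} \subseteq \Lambda$. For an integer $S$, let
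\begin{equation*}
w_S = \begin{cases} S(e_1 - e_2) & \mbox{if } d = 2 \\ S(e_1 + e_3) & \mbox{if } d \geq 3. \end{cases}
\end{equation*}

\begin{theorem}
\label{t.zeros}
If
\begin{enumerate}
\item $n^{250} \leq S \leq n^{260}$ and $\lambda \geq nb$
\item $\Gamma \subseteq \Lambda$ and $|\Gamma| \leq n^2$
\item $\mathcal C$ is a set of at most $e^{n^5}$ unit vectors in $\R^3$,
\end{enumerate}
then the following holds with probability at least $1 - \exp(-b^d n^{-300d})$. Whenever $\psi_1, \psi_2, \psi_3$ satisfy $\| \psi_i \| \leq 1$ and $\| M \psi_i \|_{\ell^2(\Lambda \setminus \Gamma)} \leq e^{-10\lambda}$, there are fewer than $n^{-10} |Q_b|$ sites $y \in Q_b$ for which some $a \in \mathcal C$ makes $u = \sum_i a_i \psi_i$ satisfy
\begin{equation}
\label{e.marked}
\begin{cases}
|u(y)| \leq e^{-10\lambda} \mbox{ and } |u(y + w_S)| \leq e^{-10\lambda} \\
\max_{x + Q_m} |u| \geq e^{-\lambda} \mbox{ for all } x \in y + Q_{2S}.
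\end{cases}
\end{equation}
\end{theorem}

We use the Cauchy problem with $\Omega = Q_b$ and $F = (Q_b \setminus Q_{b-2}) \cup (Q_b \cap (\Gamma + e_1))$, and with the height $x_1 - x_2$. The \emph{cell} of $y$ is $y + Q_{3S}$, and we only consider cells contained in $Q_b \setminus F$. Let $w = w_S$, $J = n^{50}$, and
\begin{equation*}
\ell_y = \{ y - e_1 - s(e_1 + e_2) : 0 \leq s \leq J \}.
\end{equation*}
The sites of $\ell_y$ have the same height. By \eqref{e.multi}, $K(y,x) = \pm 1$ for $x \in \ell_y$.

\subsection{Growth lemma}

Call the cell of $y$ \emph{good} if there is a set $X \subseteq \ell_y$ of at least $n^{41}$ sites, with times at least $10dm$ apart, such that the numbers $|K(y+w,x)|$ for $x \in X$ are at least $1$ and any two differ by a factor of at least $2$. These numbers depend only on the potential at the sites of the cell that are higher than $\ell_y$.

\begin{lemma}
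\label{l.growth}
A cell is good with probability at least $1 - n^{-20}$.
\end{lemma}

\begin{proof}
It suffices to find $cJ/\log n$ sites without the condition on times, since we can then thin them by a factor of $10dm$. If $d \geq 3$, then \eqref{e.multi} gives $|K(y+w,x)| = \binom{S+s}{s}$ at the $s$th site of $\ell_y$, and all sites work.

Let $d = 2$. For $a \equiv j \bmod 2$, let $\varphi(a,j)$ and $W(a,j)$ be the values of $K(y+w,\cdot)$ and $W$ at the site $y + w - e_1 - \frac a2 (e_1 - e_2) - \frac j2 (e_1 + e_2)$. The sites of $\ell_y$ are $(a,j) = (2S,2s)$. We have $\varphi(0,0) = 1$, and $\varphi = 0$ if $a < 0$ or $j < 0$. Splitting paths by their first step gives, for $(a,j) \neq (0,0)$,
\begin{equation*}
\varphi(a,j) = (W \varphi)(a-1,j-1) - \varphi(a-2,j) - \varphi(a,j-2) - \varphi(a-2,j-2).
\end{equation*}
We refer to $j$ as the row, and reveal $W$ one row at a time. Row $j$ of $\varphi$ is known before row $j$ of $W$ is revealed, and
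\begin{equation}
\label{e.row}
\varphi(a',j+1) = \sum_{a < a'} \pm W(a,j) \varphi(a,j) + (\mbox{a function of row $j-1$ of $\varphi$}).
\end{equation}
Let $T_j$ be the maximum of $|\varphi(a,i)|$ over $a \leq 2S$ and $i \leq j$. Then $T_0 = 1$ and $T_{j+1} \leq B T_j$ with $B = CS$.

\begin{claim}
$T_J \geq 2^J$ with probability at least $1 - C n^{-50}$.
\end{claim}

Split $[0,2S)$ into consecutive intervals $I_0, \dots, I_J$ of length at least $S/J$. Suppose that $|\varphi(a,j)| \geq 2^j$ for at least half of the sites of row $j$ with $a \in I_j$. This holds for $j = 0$. By \eqref{e.row} and the Kolmogorov--Rogozin inequality \cite{Rogozin}, each site of row $j+1$ with $a' \in I_{j+1}$ has $|\varphi| < 2^{j+1}$ with conditional probability at most $C (J/S)^{1/2}$. By Markov's inequality, the assumption passes to row $j+1$ except with probability $C (J/S)^{1/2} \leq C n^{-100}$. Summing over $j$ gives the claim.

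For $i \geq 1$, let $j_i$ be the first $j$ with $T_j \geq B^{10i}$. Then $T_{j_i} \leq B^{10i+1}$ and $j_{i+1} \geq j_i + 9$. The maximum $T_{j_i}$ is attained at some $(a,j_i)$. By \eqref{e.row}, for $a < a'$ the event $|\varphi(a',j+1)| \geq \frac\delta2 |\varphi(a,j)|$ has conditional probability at least $p$. Using this at most twice, we move from $(a,j_i)$ to a site with $a = 2S$. Thus, with conditional probability at least $p^2$, some even $j \in [j_i, j_i+2]$ has
\begin{equation*}
c B^{10i} \leq |\varphi(2S,j)| \leq B^{10i+3}.
\end{equation*}
The trials for different $i$ use different rows. On the event in the claim, at least $cJ/\log n$ of them have $j_i \leq J$. Azuma's inequality finishes the proof.
\end{proof}

\subsection{Small ball lemma}

The kernel $K(y,\cdot)$ has constant size on $\ell_y$, while $K(y+w,\cdot)$ takes many sizes. So, whatever the solution does on $\ell_y$, one of its values at $y$ and $y + w$ is a random sum whose coefficients take many sizes.

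\begin{lemma}
\label{l.smallball}
Fix the potential outside the cell of $y$, a vector valued $\theta$, and $s > 0$. The probability that the cell is good and
\begin{equation*}
\begin{cases}
|u^\theta(y)| \leq cs \mbox{ and } |u^\theta(y+w)| \leq cs \\
\max_{x + Q_m} |u^\theta| \geq s \mbox{ for all } x \in y + Q_{2S}
\end{cases}
\end{equation*}
is at most $e^{-n^{20}}$.
\end{lemma}

\begin{proof}
Write $u = u^\theta$. Condition on the potential higher than $\ell_y$, assume that the cell is good, and fix $X$. Let $X' = \{ x \in X : |u(x)| \geq c_2 s \}$, where $c_2 = \min\{1,\delta/2\}^{d+2}$.

\begin{claim}
The probability that the second condition holds and $|X'| < \frac12 p^{d+2} |X|$ is at most $e^{-c|X|}$.
\end{claim}

Reveal the remaining potential in order of time. For $x \in X$, wait for the first site $z_0$ of the cube $x - 3dm e_1 + Q_m$ with $|u(z_0)| \geq s$. We know $u(z_0)$ before revealing the potential at the time of $z_0$. There is a path $z_0, \dots, z_k = x$ with $k \leq d + 2$ whose steps have the form $e_1 + j(e_1 \pm e_l)$ with $j \geq 0$ and $l \geq 2$. Indeed, $d-1$ steps correct the last $d - 1$ coordinates, two opposite steps use up the remaining time, and one step with $j = 0$ corrects the parity if necessary. Each step increases the height, so the potential at $z_0, \dots, z_{k-1}$ has not been fixed.

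By \eqref{e.var} and \eqref{e.multi}, changing $W_{z_i}$ moves $u(z_{i+1})$ by at least $\delta |u(z_i)|$. So $|u(z_{i+1})| \geq \frac\delta2 |u(z_i)|$ with conditional probability at least $p$. Hence, if $z_0$ exists, then $x \in X'$ with conditional probability at least $p^{d+2}$. The trials for different $x \in X$ occupy disjoint time intervals, and the claim follows from Azuma's inequality.

Now condition on $W$ outside $X$. This determines $u|_X$. Suppose $|X'| \geq c n^{41}$. By \eqref{e.var}, the vectors $u(y)$ and $u(y+w)$ are affine in $W|_X$, with coefficients $\pm u(x)$ and $K(y+w,x) u(x)$. Since the cell is good, the map
\begin{equation*}
x \mapsto \left( \lfloor \log_2 |u(x)| \rfloor, \lfloor \log_2 |K(y+w,x) u(x)| \rfloor \right)
\end{equation*}
is at most two-to-one on $X'$. So one of its coordinates takes at least $c n^{20.5}$ values. For the corresponding sum, choose $c n^{20.5}$ sites of $X'$ whose coefficients increase in norm by a large constant factor from each to the next, and condition on the other sites. Distinct values of the potential on the chosen sites give sums at distance at least $c_2 \delta s/2$. So at most one of these values satisfies the first condition, and it has probability at most $(1-p)^{c n^{20.5}}$.
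\end{proof}

\subsection{Volume argument}
\label{s.volume}

The Cauchy data of the $\psi_i$ depend on the whole potential. We replace them by an ellipsoid that depends only on the past.

\begin{proof}[Proof of Theorem \ref{t.zeros}]
Call $y$ \emph{marked} if \eqref{e.marked} holds for some $a \in \mathcal C$. Discard the sites whose cell is not contained in $Q_b \setminus F$, of which there are at most $C S b^{d-1}$, and split the rest into residue classes modulo $20S$. If the conclusion fails, then a fraction $\frac12 n^{-10}$ of some class is marked. Fix a class, list it as $y_1, \dots, y_N$ in order of time, and condition on the potential outside its cells. Note that $N \geq b^d n^{-261d}$. By causality, a solution in one cell does not depend on the potential in later cells.

Let $\Theta \in \R^D$ list the values of $\psi_1, \psi_2, \psi_3$ on $F$. Then $D \leq C b^{d-1}$ and $|\Theta| \leq 2$. For $a \in \mathcal C$, define $v_a : Q_b \to \R^D$ by
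\begin{equation*}
v_a(x) \cdot (\theta_1,\theta_2,\theta_3) = \sum_i a_i u^{\theta_i}(x).
\end{equation*}
This is a vector valued solution with deterministic data. By stability, $|v_a| \leq e^{Cb}$, and $v_a \cdot \Theta$ is within $e^{Cb - 10\lambda}$ of $\sum_i a_i \psi_i$.

A \emph{record} is a subset of $\{1, \dots, N\}$ together with a choice of $a_k \in \mathcal C$ for each $k$ in the subset. Given a record, let $A_1 = I$ and
\begin{equation*}
A_{k+1} = A_k + e^{18\lambda} \sum_{x \in \{ y_k, y_k + w \}} v_{a_k}(x) v_{a_k}(x)^T,
\end{equation*}
with $A_{k+1} = A_k$ if $k$ is not in the subset. The matrix $A_k$ depends only on the potential in the first $k-1$ cells. For $k$ in the subset, let $u_k = A_k^{-1/2} v_{a_k}$, and let $\mathcal E_k$ be the event of Lemma \ref{l.smallball} for $u_k$, $y_k$, and $s = e^{-2\lambda}$. This event depends only on the first $k$ cells, and has conditional probability at most $e^{-n^{20}}$ given the first $k-1$. So the probability that, for some record, at least $\frac14 n^{-10} N$ of the events $\mathcal E_k$ occur is at most
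\begin{equation*}
(1 + e^{n^5})^N 2^N \exp(-\tfrac14 n^{10} N) \leq e^{-N}.
\end{equation*}
By Lemma \ref{l.growth} and independence, the probability that more than $\frac18 n^{-10} N$ cells are not good is at most $\exp(-c n^{-10} N)$. Assume that neither of these two events occurs.

Take the record given by the marked sites. Then $|v_{a_k}(x) \cdot \Theta| \leq e^{-9\lambda}$ for $x \in \{ y_k, y_k + w \}$, and so $\Theta^T A_k \Theta \leq 4 + 2N$. By the Cauchy--Schwarz inequality and \eqref{e.marked}, it follows that $\max_{x+Q_m} |u_k| \geq e^{-2\lambda}$ for all $x \in y_k + Q_{2S}$. If $|u_k| > e^{-3\lambda}$ at $y_k$ or $y_k + w$, then $\det A_{k+1} \geq e^{12\lambda} \det A_k$. Since $\det A_{N+1} \leq e^{19 \lambda D}$, this happens at most $2D \leq \frac18 n^{-10} N$ times. For every other marked site with a good cell, $\mathcal E_k$ occurs. So fewer than $\frac12 n^{-10} N$ sites of the class are marked. A union bound over the $(20S)^d$ classes gives the theorem.
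\end{proof}

\section{Rigidity}
\label{s.rigid}

This section is deterministic.

\subsection{Near-critical values}

We use two facts about a compact smooth hypersurface in $\R^{N+1}$ that is a regular level set of a polynomial of degree at most $6$. It has at most $C^N$ connected components (Milnor \cite{Milnor}). If it lies in a ball of radius $\rho$, then each component has geodesic diameter at most $C^N \rho$ (D'Acunto--Kurdyka \cite{DK}).

\begin{lemma}
\label{l.sard}
If $f : \R^N \to \R$ is a polynomial of degree at most $4$, $\gamma > 0$, and $\rho \geq 1$, then $\{ f(z) : |z| \leq \rho \mbox{ and } |\nabla f(z)| \leq \gamma \}$ is covered by $C^N$ intervals of length $C^N \gamma \rho$.
\end{lemma}

\begin{proof}
Take the level set of $\gamma^{-2} |\nabla f(z)|^2 + \rho^{-2} |z|^2 + z_{N+1}^2$ at a regular value in $(2,3)$. Every $z$ in the statement lifts to this hypersurface. On it, $|\nabla f| \leq 2\gamma$ and $|(z,z_{N+1})| \leq 2\rho$. So $f$ oscillates by at most $C^N \gamma \rho$ on each component.
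\end{proof}

\subsection{Pinned sites}

Fix $r \geq C$, $\alpha \geq r^2$, and $\tau \geq C\alpha$, and let $\ep = e^{-50\tau}$. A \emph{resonance} is a pair $(W,\psi)$ of a potential and a real function with $\| \psi \| = 1$ and $\| M_W \psi \| \leq \ep$. Its \emph{data} on a set $\Gamma$ is the vector
\begin{equation*}
Z_\Gamma(W,\psi) = (\psi|_\Gamma, (W\psi)|_\Gamma) \in \R^{2|\Gamma|}.
\end{equation*}

\begin{definition}
\label{d.pinned}
Let $(W,\psi)$ and $(W',\psi')$ be resonances with $W = W'$ outside $\Gamma$. A site $y \notin \Gamma$ is \emph{pinned} if $|\psi(y)| \geq e^{-\alpha}$ and there are resonances $(W^j,\psi^j)$ and real numbers $c_j$, for $j = 1, \dots, q$ with $1 \leq q \leq 2r+1$, such that
\begin{enumerate}
\item $W^j = W$ outside $\Gamma \cup \{ y \}$, $W^j_y \neq W_y$, and $|\psi^j(y)| \geq e^{-\alpha}$
\item $\sum_j |c_j| \leq e^\tau$
\item with $\rho = \psi'(y)/\psi(y)$ and $Z = Z_{\Gamma \cup \{ y \}}$,
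\begin{equation*}
\Big| Z(W',\psi') - \rho Z(W,\psi) - \sum_j c_j Z(W^j,\psi^j) \Big| \leq e^{-\tau/3}.
\end{equation*}
\end{enumerate}
\end{definition}

\begin{lemma}
\label{l.rigid}
For every $\Gamma \subseteq \Lambda$ with $|\Gamma| < r$, there is a family of at most $e^{Cr^2\tau}$ lists, each of at most $e^{Cr^2}$ real numbers, with the following property. For any two resonances as in Definition \ref{d.pinned}, there is a list in the family such that, for every pinned site $y$, the ratio $\psi'(y)/\psi(y)$ is within $e^{-\tau/5}$ of that list.
\end{lemma}

\begin{proof}
{\bf Step 1.} We express the resonances through a Green's function. Replace the diagonal entries of $M_W$ on $\Gamma$ by $-i$, subtract $i \ep I$, and let $G$ be the inverse. It is a complex symmetric matrix, and
\begin{equation*}
\operatorname{Im} G(x,x) = \| G(\cdot,x) \|_{\ell^2(\Gamma)}^2 + \ep \| G(\cdot,x) \|^2.
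\end{equation*}
So the entries of $G_\Gamma = G|_{\Gamma \times \Gamma}$ are at most $1$ in size, and $\| G(\cdot,x) \|^2 \leq |G(x,x)|/\ep$ for all $x$.

Let $y$ be pinned, and let $\zeta = W^j_y - W_y$, which does not depend on $j$. Let $s$, $s'$, and $s_j$ be the restrictions to $\Gamma$ of $(W+i)\psi$, $(W'+i)\psi'$, and $(W^j+i)\psi^j$. Then $G^{-1} \psi^j$ is within $2\ep$ of $-s_j - \zeta \psi^j(y) 1_{\{y\}}$. Thus
\begin{equation}
\label{e.rep}
|\psi^j(x) + G(x,\Gamma) \cdot s_j + \zeta \psi^j(y) G(x,y)| \leq 2 (\ep |G(x,x)|)^{1/2}.
\end{equation}
The same holds for $(\psi,s)$ and $(\psi',s')$ with $\zeta$ replaced by $0$. Taking $x \in \Gamma$ in \eqref{e.rep} gives $|G(y,\Gamma)| \leq C r e^\alpha$. Taking $x = y$ then gives $|G(y,y)| \leq e^{3\alpha}$.

{\bf Step 2.} We define the lists. Round the entries of $G_\Gamma$, $s$, and $s'$ to a grid of mesh $e^{-12\tau}$, obtaining a symmetric matrix $\hat G$ and vectors $\hat s$ and $\hat s'$. These do not depend on $y$, and there are at most $e^{Cr^2\tau}$ possibilities for them. Let $D_j$ be the diagonal matrix with entries $(W^j_x + i)^{-1}$ for $x \in \Gamma$. In the variables $z = (g, h, v_1, \dots, v_q)$, where $g \in \C^\Gamma$, $h \in \C$, and $v_j \in \C^\Gamma \times \C$, define
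\begin{equation*}
A_j(z) = \begin{pmatrix} \hat G + D_j & g \\ g^T & h \end{pmatrix} \quad \mbox{and} \quad P(z) = |g \cdot \hat s - 1|^2 + \sum_j |A_j(z) v_j|^2.
\end{equation*}
With $\eta = e^{-4\tau}$ and $\gamma = e^{-\tau/4}$, let
\begin{equation*}
f(z) = \operatorname{Re}(g \cdot \hat s') - \eta^{-3} P(z).
\end{equation*}
This is a polynomial of degree $4$ in at most $Cr^2$ real variables. Given the rounded data, it depends only on $D_1, \dots, D_q$, for which there are at most $e^{Cr^2}$ choices. For each choice, apply Lemma \ref{l.sard} with radius $e^{7\alpha}$ and gradient bound $2\gamma$, and put one point of each interval on the list. The intervals have length at most $\frac12 e^{-\tau/5}$. So it suffices to find a $z$ with
\begin{equation}
\label{e.goal}
|z| \leq e^{7\alpha}, \quad |\nabla f(z)| \leq 2\gamma, \quad \mbox{and} \quad |f(z) - \rho| \leq \gamma.
\end{equation}

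{\bf Step 3.} We find this point. Let $a = -\psi(y)$, and define $z^0$ by
\begin{equation*}
g^0 = \frac{G(y,\Gamma)}{a}, \quad h^0 = \frac{G(y,y) + \zeta^{-1}}{a^2}, \quad v_j^0 = (s_j, \sigma_j), \quad \sigma_j = a \zeta \psi^j(y).
\end{equation*}
By Step 1, we have $|z^0| \leq e^{6\alpha}$, $|v_j^0| \leq C$, $|\sigma_j| \geq \delta e^{-2\alpha}$, and
\begin{equation*}
P(z^0) \leq \eta^5 \quad \mbox{and} \quad |g^0 \cdot \hat s' - \rho| \leq \eta^2.
\end{equation*}

\begin{claim}
If $|z - z^0| \leq \eta$ and $P(z) \leq C \eta^4$, then $|(g - g^0) \cdot \hat s'| \leq \frac12 \gamma \eta$.
\end{claim}

Write $\dot g = g - g^0$ and $\dot h = h - h^0$. Both $A_j(z) v_j$ and $A_j(z^0) v_j^0$ are $O(\eta^2)$. Since the matrices are symmetric, $v_j^0 \cdot (A_j(z) - A_j(z^0)) v_j = O(\eta^2)$. Replacing $v_j$ by $v_j^0$ costs $O(\eta^2)$, and gives
\begin{equation*}
|\sigma_j (2 \dot g \cdot s_j + \dot h \sigma_j)| \leq C \eta^2.
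\end{equation*}
Multiply by $c_j/\sigma_j$ and sum. By Definition \ref{d.pinned}, $\sum_j c_j s_j = s' - \rho s + O(e^{-\tau/3})$. Since $\psi'(y) - \rho \psi(y) = 0$, also $\sum_j c_j \sigma_j = O(e^{-\tau/3})$. Therefore
\begin{equation*}
|\dot g \cdot (s' - \rho s)| \leq C e^{-\tau/3} \eta + C e^{\tau + 2\alpha} \eta^2.
\end{equation*}
The first term of $P$ gives $|\dot g \cdot \hat s| \leq C \eta^2$, and $|\rho| \leq e^\alpha$. The claim follows.

Let $z$ maximize $f(z) - \gamma \eta^{-1} |z - z^0|^2$ over $|z - z^0| \leq \eta$. Since $f(z) \geq f(z^0)$ and $|\hat s'| \leq C$, we have $P(z) \leq C \eta^4$. The claim now gives
\begin{equation*}
\gamma \eta^{-1} |z - z^0|^2 \leq f(z) - f(z^0) \leq \tfrac12 \gamma \eta + \eta^2 < \gamma \eta.
\end{equation*}
So the maximum is interior and $\nabla f(z) = 2 \gamma \eta^{-1} (z - z^0)$. This proves \eqref{e.goal}.
\end{proof}

\section{Proof of the local estimate}
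\label{s.proof}

We use the following scales.
\begin{center}
\begin{tabular}{rl}
$r = n^2$ & number of resampled sites \\
$m = d^2 R^2$, $R = n^4$ & resolution of unique continuation \\
$b = n^{400d}$ & size of the cube \\
$e^{-\lambda}$, $\lambda = b R^{d+2}$ & lower bound at the origin \\
$e^{-\alpha}$, $\alpha = n \lambda$ & lower bound at most sites \\
$e^{-\tau}$, $\tau = n \alpha$ & precision of the linear algebra
\end{tabular}
\end{center}
Note that $50 \tau \leq n^{410d}$. Below, $o(1)$ denotes a quantity that tends to $0$ as $n \to \infty$, at a rate that depends only on $d$ and the law of $V_0$.

\begin{proof}[Proof of Theorem \ref{t.main}]
Suppose that the probability exceeds $e^{-n}$. For each potential $W$ in the event, fix a function $\psi_W$ as in the statement. Then $(W,\psi_W)$ is a resonance, and we write $Z_\Gamma(W)$ for its data.

{\bf Step 1.} We show that $\psi_W$ is rarely small. Apply Theorem \ref{t.uc} with $\Gamma = \emptyset$. Apply Theorem \ref{t.zeros} with $\Gamma = \emptyset$, $\mathcal C = \{ (1,0,0) \}$, $C_0 \lambda$ in place of $\lambda$, and $S = j n^{250}$ for each $1 \leq j \leq 4n^4$. Remove the exceptional events. This leaves a set $\mathcal A$ of potentials with $\P[\mathcal A] \geq e^{-n-1}$.

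\begin{claim}
\label{cl.large}
If $W \in \mathcal A$, then $|\psi_W| < e^{-\alpha}$ on at most $n^{-4} |Q_b|$ sites of $Q_b$.
\end{claim}

Call these sites small, and let $w = w_{n^{250}}$. Tile $\Z^d$ by progressions of length $4n^4$ and step $w$. At most $\frac12 n^{-4} |Q_b|$ tiles meet $Q_b$. If the claim fails, then at least $\frac12 n^{-4} |Q_b|$ small sites are followed by another small site in their tile. So, for some $1 \leq j \leq 4n^4$, there are $n^{-10} |Q_b|$ sites $y$ such that $y$ and $y + jw$ are both small. By Theorem \ref{t.uc}, these sites satisfy \eqref{e.marked} with $u = \psi_W$. This contradicts Theorem \ref{t.zeros}.

{\bf Step 2.} We set up the resampling. Let $k_0 = \lceil n^{3/2} \rceil$. Let $x_1, \dots, x_{k_0}$ be a uniformly random segment of $k_0$ sites in $Q_b$. Extend it to a sequence $X = (x_1, \dots, x_r)$ by sampling the other sites of $Q_b$ uniformly without replacement. Let $\Gamma_j = \{ x_1, \dots, x_j \}$. Independently, let $k$ be uniform on $\{ 0, \dots, r-1 \}$, and let $W$ have the law $\mu = \P[\,\cdot \mid \mathcal A]$. Write $y = x_{k+1}$.

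\begin{claim}
\label{cl.flip}
If an event is determined by $X$, $k$, and $W|_{\Lambda \setminus \Gamma_k}$ and has probability $o(1)$, then the probability that it holds after changing $W_y$ is also $o(1)$.
\end{claim}

Fix $X$. Let $\mu_j$ be the law of $W|_{\Lambda \setminus \Gamma_j}$, and let $D_j \geq 0$ be its relative entropy with respect to the original product law. Then $D_0 \leq n+1$. Let $\tilde \mu_j$ be the product of $\mu_{j+1}$ with the original law of the potential at $x_{j+1}$. By the chain rule, the relative entropy of $\mu_j$ with respect to $\tilde \mu_j$ is $D_j - D_{j+1}$. Its average over $j$ is at most $(n+1)/r$. By Pinsker's inequality, the expected total variation distance between $\mu_k$ and $\tilde \mu_k$ is $o(1)$. Changing $W_y$ multiplies $\tilde \mu_k$ by at most $1/p$, and the claim follows.

{\bf Step 3.} We show that $y$ is likely to be pinned. Let $\mathcal A_X$ be the set of $W' \in \mathcal A$ with $|\psi_{W'}| \geq e^{-\alpha}$ on $\Gamma_r$. By Claim \ref{cl.large}, $W \in \mathcal A_X$ with probability $1 - o(1)$. Let $\mathcal F_j$ be the set of $W' \in \mathcal A_X$ that agree with $W$ outside $\Gamma_j$, and let $\mathcal F^* = \mathcal F_{k+1} \setminus \mathcal F_k$. Changing $W_y$ exchanges $\mathcal F_k$ and $\mathcal F^*$. By Claim \ref{cl.flip}, $\mathcal F^*$ is non-empty with probability $1 - o(1)$.

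We measure the dimension spanned by the data of a set $\mathcal F \subseteq \mathcal A$ with
\begin{equation*}
A(\mathcal F,\Gamma) = I + e^{2\tau} \sum_{W' \in \mathcal F} Z_\Gamma(W') Z_\Gamma(W')^T \quad \mbox{and} \quad \Phi(\mathcal F,\Gamma) = \log \det A(\mathcal F,\Gamma).
\end{equation*}
The function $\Phi$ is non-negative and non-decreasing in both arguments. For the second argument, this follows from $\det(I + BB^T) = \det(I + B^T B)$. Let $\Phi_j = \Phi(\mathcal F_j,\Gamma_j)$.

\begin{claim}
\label{cl.upper}
$\Phi_r \leq r (2\tau + 2r)$.
\end{claim}

Let $\mathcal J$ be the standard symplectic matrix on $\R^{2r}$. By \eqref{e.green}, the data of any two members of $\mathcal F_r$ satisfy $|Z \cdot \mathcal J Z'| \leq 2\ep$. Let $Y$ be the $e^{-2\tau}$-span of these data. Any two unit vectors of $Y$ satisfy $|v \cdot \mathcal J v'| \leq 2^{r+1} e^{4\tau} \ep < 1$. So $Y \cap \mathcal J Y = \{ 0 \}$ and $\dim Y \leq r$. Thus at most $r$ eigenvalues of $A(\mathcal F_r,\Gamma_r)$ exceed $1 + e^{-2\tau}$, and all are at most $C 2^r e^{2\tau}$. This gives the claim.

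\begin{claim}
\label{cl.increment}
With probability $1 - o(1)$, we have $\Phi_{k+1} - \Phi(\mathcal F^*,\Gamma_{k+1}) \leq 3\tau$.
\end{claim}

Write $Z = Z_{\Gamma_{k+1}}$. Let $\mathcal F$ be either $\mathcal F_k$ or $\mathcal F^*$, let $\omega$ be the value of the potential at $y$ on $\mathcal F$, and let $A = A(\mathcal F,\Gamma_{k+1})$. There is a vector $\ell$ with $|\ell| \leq C$ and $\ell \cdot Z(W') = (W'_y - \omega) \psi_{W'}(y)$ for all $W'$. Then $A \ell = \ell$. So the norm $|v|_*^2 = v \cdot A^{-1} v$ satisfies
\begin{equation}
\label{e.dual}
|v|_* \geq c |\ell \cdot v|, \quad \mbox{while} \quad |\ell \cdot Z(W')| \geq \delta e^{-\alpha} \quad \mbox{for } W' \in \mathcal F_{k+1} \setminus \mathcal F.
\end{equation}
Take $\mathcal F = \mathcal F_k$. If there is a $W' \in \mathcal F^*$, then
\begin{equation*}
\Phi_{k+1} - \Phi_k \geq \log(1 + e^{2\tau} |Z(W')|_*^2) \geq 2\tau - 3\alpha.
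\end{equation*}
So the non-negative variable $\Phi_{k+1} - \Phi_k$ is at least $(2 - o(1)) \tau$ with probability $1 - o(1)$. By Claim \ref{cl.upper}, its mean is at most $(2 + o(1)) \tau$. Hence it exceeds $3\tau$ with probability $o(1)$. Claim \ref{cl.flip} gives the same for $\Phi_{k+1} - \Phi(\mathcal F^*,\Gamma_k)$, and the claim follows by monotonicity.

\begin{claim}
\label{cl.pinned}
If $\mathcal F^* \neq \emptyset$ and the inequality in Claim \ref{cl.increment} holds, then $y$ is pinned, with respect to $\Gamma_k$, for every pair $W', W'' \in \mathcal F_k$.
\end{claim}

Take $\mathcal F = \mathcal F^*$ in \eqref{e.dual}. Let $v = Z(W'') - \rho Z(W')$ with $\rho = \psi_{W''}(y)/\psi_{W'}(y)$. We may assume $W' \neq W''$. Since $\ell \cdot v = 0$, the $|\cdot|_*$ distance from $Z(W')$ to $\R v$ is at least $c e^{-\alpha}$. Adding $W'$ and $W''$ to $\mathcal F^*$ multiplies $\det A$ by at least $e^{4\tau}$ times the Gram determinant of their data in the norm $|\cdot|_*$. Therefore
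\begin{equation*}
e^{3\tau} \geq c e^{4\tau - 2\alpha} |v|_*^2,
\end{equation*}
and $|v|_* \leq e^{-\tau/3}$. Let $v' = A^{-1} v$ and $c_{\tilde W} = e^{2\tau} Z(\tilde W) \cdot v'$. Then
\begin{equation*}
v = v' + \sum_{\tilde W \in \mathcal F^*} c_{\tilde W} Z(\tilde W) \quad \mbox{and} \quad |v'|^2 + e^{-2\tau} \sum_{\tilde W \in \mathcal F^*} c_{\tilde W}^2 = |v|_*^2.
\end{equation*}
So $|v'| \leq e^{-\tau/3}$ and $\sum |c_{\tilde W}| \leq 2^{r/2} e^{2\tau/3} \leq e^\tau$. By Carath\'eodory's theorem, the sum can be rewritten with at most $2r+1$ terms without increasing $\sum |c_{\tilde W}|$. This verifies Definition \ref{d.pinned}.

{\bf Step 4.} We derive a contradiction. Let $W^1 = W$. Draw $W^2$ and $W^3$ independently from $\mu$ conditioned to agree with $W$ outside the segment $\Gamma_{k_0}$. Given $X$, each $W^i$ has law $\mu$. Since $\mu \leq e^{n+1} \P$, any two of them coincide with probability at most $e^{n+1} (1-p)^{k_0} = o(1)$. So, with probability $1 - o(1)$, we have $k \geq k_0$, the $W^i$ are distinct members of $\mathcal F_k$, and, by Step 3, the site $y$ is pinned for both $(W^1,W^2)$ and $(W^1,W^3)$. Given $k \geq k_0$, the sites $x_1, \dots, x_k$, and the $W^i$, the site $y$ is uniform on $Q_b \setminus \Gamma_k$. By Markov's inequality, with probability $1 - o(1)$, nine tenths of the sites of $Q_b$ are pinned for both pairs.

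Take any two lists $\mathcal L, \mathcal L'$ from the family that Lemma \ref{l.rigid} assigns to $\Gamma_k$. For all $\rho_1, \rho_2 \in \mathcal L$ and $\rho_1', \rho_2' \in \mathcal L'$, choose a unit vector in $\R^3$ orthogonal to $(1,\rho_1,\rho_1')$ and $(1,\rho_2,\rho_2')$. This gives a set $\mathcal C$ of at most $e^{Cr^2} \leq e^{n^5}$ vectors. Apply Theorem \ref{t.zeros} to each such $\mathcal C$, with $\Gamma = \Gamma_{k_0}$, $S = n^{250}$, and $4 C_0 \alpha$ in place of $\lambda$. Apply Theorem \ref{t.uc} with $\Gamma = \Gamma_{k_0}$ and $4\alpha$ in place of $\lambda$. For fixed $X$ and $k$, the exceptional events have total $\P$-probability at most
\begin{equation*}
\exp(C r^2 \tau - b^d n^{-300d}) + e^{-cn^4} \leq 2 e^{-cn^4}.
\end{equation*}
Here we used $r^2 \tau = b n^{4d+14}$ and $d \geq 2$. So their $\mu$-probability is $o(1)$. Fix an outcome for which $W^1$ avoids them and all the properties in the previous paragraph hold. Write $\psi_i = \psi_{W^i}$.

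\begin{claim}
\label{cl.indep}
If $a \in \R^3$ is a unit vector and $u = \sum_i a_i \psi_i$, then $\max_{Q_{b+1}} |u| \geq 2 e^{-4\alpha}$.
\end{claim}

The three potentials are distinct, agree outside $\Gamma_{k_0}$, and take two values at each site. So, after relabeling for this claim only, there are $x, x' \in \Gamma_{k_0}$ with $W^1_x = W^2_x \neq W^3_x$ and $W^1_{x'} \neq W^2_{x'}$. Recall that $|\psi_i| \geq e^{-\alpha}$ on $\Gamma_{k_0}$. Let $U = \ep + \max_{Q_{b+1}} |u|$. Evaluating $M_{W^1} u$ at $x$ gives $|a_3| \leq C e^\alpha U$. Evaluating it at $x'$ then gives $|a_2| \leq C e^{2\alpha} U$. Finally, evaluating $u$ at $x$ gives $|a_1| \leq C e^{3\alpha} U$. Since $|a| = 1$, the claim follows.

At least half of the sites $z \in Q_b$ are at $\ell^\infty$ distance at least $b/50$ from $\Gamma_{k_0}$ and have $z$ and $z + w_S$ pinned for both pairs. Let $\mathcal L$ and $\mathcal L'$ be the lists that Lemma \ref{l.rigid} provides for the two pairs, and let $\mathcal C$ be the corresponding set. For each such $z$, there is an $a \in \mathcal C$ for which $u = \sum_i a_i \psi_i$ satisfies
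\begin{equation*}
|u(z)| \leq 2 e^{-\tau/5} \quad \mbox{and} \quad |u(z + w_S)| \leq 2 e^{-\tau/5}.
\end{equation*}
By Claim \ref{cl.indep} and Theorem \ref{t.uc} applied to $u/2$, we also have $\max_{x + Q_m} |u| \geq e^{-4 C_0 \alpha}$ for all $x \in z + Q_{2S}$. Since $\tau = n\alpha$, half of the sites of $Q_b$ satisfy \eqref{e.marked} with $4 C_0 \alpha$ in place of $\lambda$. This contradicts Theorem \ref{t.zeros}.
\end{proof}

\end{document}
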